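\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\bH}{\mathbf H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\e}{\epsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textsc{#1.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\hol}{hol}

\title{Amenable Schreier graphs and the growth of lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a cocompact lattice in a simple Lie group of real rank at least two, equipped with the word metric of an arbitrary finite generating set. We prove that the growth rates of the subgroups of infinite index are bounded away from the growth rate of $\Gamma$. More generally, in every finitely generated Zariski dense subgroup of such a lattice, a subgroup has full growth rate if and only if its Schreier graph is amenable. This carries the criterion of Kesten, Grigorchuk, Cohen and Brooks from negative curvature to arbitrary rank. The main tool is a rigidity theorem for stationary walks with dependent increments, which is based on sum-product estimates.
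\end{abstract}

\section{Introduction and statement of main results}

Kesten's theorem \cite{Ke} detects amenability through the return probabilities of a random walk. In its geometric counterpart, the random walk is replaced by geodesics. Let $\Gamma$ be a group with a finite symmetric generating set $S$, word length $|\cdot|$ and balls $B_n$. The \emph{growth rate} of a subgroup $H$ is
\[\delta(H):=\limsup_{n\to\infty}\tfrac1n\log\#(H\cap B_n).\]
The Schreier graph of $H$ is amenable if and only if $\Gamma/H$ carries an invariant mean. The amenability problem asks when this is equivalent to $\delta(H)=\delta(\Gamma)$.

Grigorchuk and Cohen (\cite{Gr,Co}) obtained the equivalence for normal subgroups of free groups, and Brooks (\cite{Br}) its analogue for covers of hyperbolic manifolds. Stadlbauer's extension of Kesten's theorem to Markov maps (\cite{St}) opened a dynamical approach, which Jaerisch, Rocha and Stadlbauer (\cite{JRS}) extended to graphs and applied to non-normal subgroups of Kleinian groups. Coulon, Dal'Bo and Sambusetti (\cite{CDS}) solved the problem for all word metrics on hyperbolic groups, and Coulon, Dougall, Schapira and Tapie (\cite{CDST}) for strongly positively recurrent actions on hyperbolic spaces. For recent growth gaps in acylindrically hyperbolic groups, see Ding and Yang (\cite{DY}). All these results rely on a Markov structure or on some form of negative curvature. Some hypothesis is needed, since the first factor of $F_3\times F_2$ has full growth with respect to the standard generators.

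We solve the problem for a class of groups in which neither tool is available.

\medskip\noindent\textbf{Theorem A} (cf.\ Theorems \ref{t:hard} and \ref{t:easy})\textbf{.}
\textit{Let $G$ be a connected simple Lie group with finite centre and real rank at least two. Let $\Gamma$ be a finitely generated Zariski dense subgroup of a cocompact lattice in $G$, and let $S$ be any finite symmetric generating set of $\Gamma$. Then a subgroup $H$ of $\Gamma$ satisfies $\delta(H)=\delta(\Gamma)$ if and only if its Schreier graph is amenable.}

\medskip
For the lattice itself, property (T) turns the criterion into a uniform gap.

\medskip\noindent\textbf{Theorem B} (cf.\ Theorem \ref{t:hard})\textbf{.}
\textit{Let $\Gamma$ be a cocompact lattice in $G$. For every finite symmetric generating set there are $c,C>0$ such that
\[\#(\gamma H\cap B_n)\le Ce^{-cn}\,\#B_n\]
for all subgroups $H$ of infinite index, all $\gamma\in\Gamma$ and all $n$. In particular, $\delta(H)\le\delta(\Gamma)-c$.}

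\medskip
For the metric of the symmetric space, such a gap was found by Corlette (\cite{Cor}) in rank one and by Leuzinger and Quint (\cite{Le,Qu}) in higher rank. Co-amenable normal subgroups of Anosov groups, again with lengths given by the ambient Lie group, are studied in \cite{DOT}. These results do not pass to word metrics, because a quasi-isometry need not preserve a strict inequality between growth rates. Indeed, Skenderi and Yehuda (\cite{SY}) show that the gap can be made arbitrarily small by changing $S$. Our constants are not effective, and non-uniform lattices are not covered (see Remark \ref{r:end}).

The proof runs as follows. A subgroup of full growth yields a stationary geodesic walk of maximal entropy. If the shadows of typical elements of this walk overlap boundedly, then a density argument produces an invariant mean (Section 6). In higher rank, large overlaps can occur, but they force two typical orbits to run parallel to each other in a flat. Theorem \ref{t:rigid} shows that a walk with many parallel orbits has the entropy of Haar measure, which the decay of matrix coefficients rules out. This requires that the limit point of the walk avoids subvarieties (Section 3) and that holonomies then generate full dimension (Section 4).

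Several ideas come from elsewhere. The rigidity theorem is modelled on the high entropy method of Einsiedler and Katok (\cite{EK}), although no measure invariant under a torus is given here. Its entropy computation is in the spirit of Ledrappier and Young (\cite{LY}) and uses the convexity of submodular functions which are linear along the diagonal (see \cite{Mu}). The flattening argument is that of Bourgain and Gamburd (\cite{BG}). The density argument is related to Jaworski's strong approximate transitivity (\cite{Ja}), and Theorem \ref{t:easy} adapts Roblin's averaging argument (\cite{Ro}).

\section{Geodesic shifts, extensions and entropy}

Let $G,\Gamma,S$ be as in Theorem A and set $\delta:=\delta(\Gamma)>0$. Dividing by the centre affects neither growth rates nor amenability, so we assume that $G\subset GL(\fg)$. Apart from discreteness, the ambient lattice is used only through the following property.
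\begin{enumerate}
\item[(A)] In a suitable basis, the matrices of $\Gamma$ have entries in a real number field. Every subgroup of $\Gamma$ acts completely reducibly on all tensor powers of $\fg$.
\end{enumerate}
Indeed, by Margulis's arithmeticity theorem and Godement's criterion (see \cite{Ma}), the lattice is commensurable with the image of the integer points of a semisimple $\mathbb Q$-group without non-trivial rational unipotent elements. The Zariski closure of any group of integer points is defined over $\mathbb Q$. So is its unipotent radical, which is therefore trivial.

\subsection{Flags and shadows}

Fix a Cartan decomposition $G=K\exp(\fa^+)K$ with projection $\kappa:G\to\fa^+$. Put $a(p):=\exp p$ and $\ell(g):=\|\kappa(g)\|$, which is comparable with $\log\|g\|$. Let $2\rho$ be the sum of the positive roots with multiplicities. Both $\ell$ and $2\rho\circ\kappa$ are subadditive. For $p\in\fa$, let $M_p$ be its centraliser and $U_p$ the unipotent group of the roots with $\alpha(p)>0$. Set $P_p:=M_pU_p$ and $\cF_p:=G/P_p$. For $p$ in the interior of $\fa^+$, we write $P$, $\cF$ and $U^-$ for $P_p$, $\cF_p$ and $U_{-p}$.

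Conjugation by $a(p)$ multiplies each matrix entry by the exponential of a difference of two weights. This gives the following standard fact. If $p\ne0$ is fixed and $\ell(\beta),\ell(\beta')=o(R)$, then $\beta a(Rp)\beta'$ determines the flag $\beta P_p$ up to $e^{-cR}$. Conversely, this flag, known up to $e^{-CR}$, determines the point $\beta a(Rp)K$ up to $o(R)$.

Let $m$ be a weak limit, as $s\downarrow\delta$, of the normalisations of $\sum_\gamma e^{-s|\gamma|}\mathrm{Dirac}_{\gamma P}$. By the triangle inequality,
\begin{equation}\label{e:m}
m\ge e^{-\delta|\gamma|}\gamma_*m\qquad(\gamma\in\Gamma).
\end{equation}
The support of $m$ is invariant, hence Zariski dense. We also write $m$ for its image in $\cF_p$.

\begin{lemma}\label{l:shadow}
Let $\gamma=kal$ and $\gamma'=k'a'l'$ be Cartan decompositions. Suppose that $\gamma l^{-1}uP=\gamma'l'^{-1}u'P$, where $u,u'\in U^-$ and $\ell(u),\ell(u')\le C$. Then, with $w:=\kappa(\gamma')-\kappa(\gamma)$,
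\[u^{-1}l\gamma^{-1}\gamma'l'^{-1}u'=q_1a(w)=a(w)q_2,\]
where $\ell(q_1)$ and $\ell(q_2)$ are bounded in terms of $C$.
\end{lemma}
\begin{proof}
We have $\gamma l^{-1}u=\beta a$, where $\beta=kaua^{-1}$ is bounded, and likewise for $\gamma'$. Hence $q:=\beta^{-1}\beta'$ is a bounded element of $P$. The left hand side is $a^{-1}qa'$, so take $q_1=a^{-1}qa$ and $q_2=a'^{-1}qa'$.
\end{proof}

\subsection{Extensions of the geodesic shift}

Order $S$, and call a word \emph{normal} if it is lexicographically first among the shortest words representing the same element. Subwords of normal words are normal. Let $\Sigma\subset S^{\mathbb Z}$ consist of the sequences whose finite subwords are normal, and let $\theta$ be the shift. Put $g_n(x):=x_1\cdots x_n$ and $g_{-n}(x):=(x_{1-n}\cdots x_0)^{-1}$. The past and the future are $\cP:=\sigma(x_i:i\le0)$ and $\cQ:=\sigma(x_i:i\ge1)$. We only use that the words are geodesic and represent distinct elements, so every statement below has a time-reversed version.

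A compact metrisable $\Gamma$-space $\Omega$ defines the extension $(x,\omega)\mapsto(\theta x,x_1^{-1}\omega)$. Given an invariant probability measure of the extension, set
\[h^+(\omega):=H(x_1\mid\cP,\omega),\qquad h^-(\omega):=H(x_0\mid\cQ,\omega).\]
The chain rule gives $H(g_n\mid\cP,\omega)=nh^+(\omega)$. Hence $h^+(\omega)\le\delta$. In case of equality, the marginal on $\Sigma$ has entropy $\delta$, and $\omega$ is independent of $\cQ$ given $\cP$.

\begin{lemma}\label{l:usc}
(i) Suppose that $(X_j,Y_j)\to(X,Y)$ in law, with values in the product of a finite set and a compact metric space. Then $H(X\mid Y)\ge\limsup H(X_j\mid Y_j)$.

(ii) Let $X_j$ be random normal words of lengths $n_j\to\infty$, let $\omega_j$ be random points of $\Omega$, and let $k$ be uniform in $[0,n_j)$. Every limit law of $(\theta^kX_j,g_k^{-1}\omega_j)$ is invariant and satisfies $h^+(\omega)\ge\liminf H(X_j\mid\omega_j)/n_j$.
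\end{lemma}
\begin{proof}
For (i), approximate $Y$ by finite partitions with null boundaries. For (ii), the chain rule bounds $H(X_j\mid\omega_j)/n_j$, up to $o(1)$, by the entropy of the letter at $k+1$ given $g_k^{-1}\omega_j$ and the preceding $L$ letters. Apply (i) and let $L\to\infty$.
\end{proof}

Let $\mu$ be an ergodic measure on $\Sigma$. By the multiplicative ergodic theorem (see \cite{Ka}), there are a \emph{drift} $v\in\fa^+$ and a measurable map $\zeta:\Sigma\to G$ such that, almost surely,
\begin{equation}\label{e:met}
\ell\big(g_n^{-1}\zeta(x)a(nv)\big)=o(|n|)\quad(n\to\pm\infty),\qquad g_n^{-1}\zeta(x)M_v=\zeta(\theta^nx)M_v.
\end{equation}
The flag $\xi^+:=\zeta P_v$ is $\cQ$-measurable and $\xi^-:=\zeta P_{-v}$ is $\cP$-measurable. As $\Gamma$ is discrete, $H(g_{\pm n}\mid\xi^\pm)=o(n)$. Hence $h^+(\xi^+)=h^-(\xi^-)=0$.

\begin{proposition}\label{p:mu}
Let $Y$ be a $\Gamma$-set without finite orbits, with an equivariant map to $\Omega$. Suppose that there are $n_j\to\infty$ and $y_j,y_j'\in Y$ such that $E_j:=\{\gamma:|\gamma|=n_j,\ \gamma y'_j=y_j\}$ has $e^{(\delta-o(1))n_j}$ elements. Then there is an ergodic measure $\mu$ of entropy $\delta$ with $2\rho(v)>\delta$. Moreover, there is a map $\lambda:\Sigma\to\mathrm{Prob}(\Omega)$ which is measurable mod $\mu$ with respect to each of $\cP$ and $\cQ$ and satisfies $\lambda(\theta x)=x_1^{-1}\lambda(x)$.
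\end{proposition}
\begin{proof}
We use the uniform decay of matrix coefficients (\cite{Oh}): there are $c,C>0$ such that $|\langle\pi(g)f',f\rangle|\le Ce^{-c\ell(g)}\|f\|\|f'\|$ for all $K$-invariant vectors of all unitary representations of $G$ without invariant vectors.

The set $E_j$ lies in a coset $H\gamma_0$ of a subgroup of infinite index. Let $B:=\{\ell\le1\}$, and consider $f=\sum_{h\in H}\mathbf 1_{hB}$ and $f'=\sum_{h\in H}\mathbf 1_{h\gamma_0B}$ in $L^2(H\backslash G)$. Their norms are bounded independently of $j$. The density of Haar measure in Cartan coordinates is at most $Ce^{2\rho}$. Integration of the matrix coefficient over $\{2\rho\circ\kappa\le t+C\}$ therefore gives
\[\#\{\gamma\in H\gamma_0:2\rho(\kappa(\gamma))\le t\}\le Ce^{(1-c')t}\]
for some $c'\in(0,1)$. Hence $2\rho(\kappa(\gamma))\ge(1+c')\delta n_j$ for all but a vanishing proportion of $E_j$.

Apply Lemma \ref{l:usc} and its time reversal to a uniform element of $E_j$ and the image of $y_j$. The limit satisfies $h^\pm(\omega)=\delta$. By subadditivity, it also satisfies $\int2\rho(\kappa(g_k))\ge(1+c')\delta k$ for all $k$. The ergodic decomposition is measurable with respect to $(\cP,\omega)$ and to $(\cQ,\omega)$, so $h^\pm(\omega)=\delta$ for almost every component. Choose such a component with $2\rho(v)>\delta$. Let $\mu$ be its marginal and $\lambda(x)$ the law of $\omega$ given $x$.
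\end{proof}

\emph{From now on, $\mu$ is an ergodic measure of entropy $\delta$ with $2\rho(v)>\delta$.} For $E\in\cP$ of positive measure, let $\mu_E$ be the conditional measure and $\tau_k$ the $k$-th return time to $E$. Let $A_E(x)\subset\Gamma$ be the set of values which the $g_{\tau_k}$, $k\ge1$, take with positive probability given the past of $x$.

\begin{lemma}\label{l:return}
Under $\mu_E$ we have $H(g_{\tau_k}\mid\cP)=\delta\int\tau_k=\delta k/\mu(E)$. Moreover, there is $c>0$ with
\[\int\sum_{\gamma\in A_E(x)}e^{-s|\gamma|}\,d\mu_E(x)\ge\frac c{s-\delta}\qquad(\delta<s<\delta+1).\]
\end{lemma}
\begin{proof}
The function $I_n:=-\log\mu([x_1\dots x_n]\mid\cP)$ is a Birkhoff sum of a function with mean $\delta$, and $\tau_k$ is a stopping time. So the first claim is Kac's formula. Given the past, different $k$ give different elements. The integral is therefore $\sum_k\int e^{I_{\tau_k}-s\tau_k}d\mu_E$, which is at least $\sum_ke^{-(s-\delta)k/\mu(E)}$ by Jensen's inequality.
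\end{proof}

\section{Non-concentration near subvarieties}

Fix an even integer $D$. Let $V$ be the span of the $G$-orbit of the $D$-th tensor power of the line $\bigwedge^{\mathrm{top}}\mathrm{Lie}(U_v)$. This line is the top eigenspace of $v$, so $V$ is absolutely irreducible. We regard $\cF_v$ and $\cF_{-v}$ as subsets of $\mathbb P(V)$ and $\mathbb P(V^*)$. As $D$ grows, the linear forms on $V$ exhaust the polynomial functions on $\cF_v$.

Let $W(x)\subset V$ be the span of the support of the law of $\xi^+$ given $\cP$. Then $x_1W(\theta x)\subset W(x)$. By ergodicity, equality holds and $r:=\dim W$ is constant. Define $W^*(x)\subset V^*$ in the same way from $\xi^-$ and $\cQ$. The aim of this section is to show that $W=V$, so that the next lemma applies to all hyperplanes.

\begin{lemma}\label{l:nc}
There are $\sigma>0$ and increasing sets $\Sigma_N$ with $\mu(\Sigma_N)\to1$ such that
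\[\mu\{x\in\Sigma_N:\dist(\xi^+(x),Y)\le e^{-t}\}\le e^{-\sigma t}\]
for all $t\ge N$ and all subspaces $Y\subset V$ of dimension less than $r$.
\end{lemma}
\begin{proof}
Let $\Sigma(n,\e)$ be the set of $x$ such that $\mu[x_1\dots x_n]\le e^{-(\delta-\e)n}$ and the empirical measure of $(\theta^kx,\xi^+(\theta^kx))$, $0\le k<n$, is $\e$-close to the law of $(x,\xi^+(x))$. Almost every $x$ lies in $\Sigma(n,\e)$ for all large $n$. Choose $C$ such that the generators are $e^{C-1}$-Lipschitz on $\mathbb P(V)$. It suffices to find $\e>0$ such that $\Sigma(n,\e)\cap\{\dist(\xi^+,Y)\le e^{-Cn}\}$ has measure at most $e^{-\e n}$, for all large $n$ and all $Y$ of dimension $r-1$.

If there is none, then there are $\e_j\to0$, $n_j\to\infty$ and $Y_j$ for which this set meets at least $e^{(\delta-2\e_j)n_j}$ cylinders of length $n_j$. Choose one of its points in each of them, and apply Lemma \ref{l:usc} to the uniform measure on these points and to $Y_j$. We obtain an extension of $\mu$ by a subspace $Y$ with $\xi^+\subset Y$ and $h^+(Y)=\delta$. Thus $Y$ is independent of $\xi^+$ given $\cP$. This forces $W\subset Y$, which is impossible.
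\end{proof}

\begin{lemma}\label{l:zero}
For every $\e>0$ and all large $t$, there is a set of measure at least $1-\e$ on which the values of $W$ are covered by $e^{\e t}$ balls of radius $e^{-t}$. The same holds for $W^*$.
\end{lemma}
\begin{proof}
Let $\e'>0$ be small. Choose $C$ such that, with $n=\lceil Ct\rceil$, the word $x_1\dots x_n$ determines $\xi^+$ up to $e^{-(r+2)t}$ on a set $\Sigma'\subset\Sigma_N$ of measure close to one. By the theorems of Shannon--McMillan--Breiman and Birkhoff, we may assume that $\mu[x_1\dots x_n]\ge e^{-(\delta+\e')n}$ and $\mu([x_1\dots x_n]\mid\cP)\le e^{-(\delta-\e')n}$ on $\Sigma'$. We may also assume that $\Sigma'$ fills at least half of every cylinder of length $n$ which it meets.

Outside a set of measure $\e$, we have $\mu(\Sigma'\mid\cP)(x)\ge1/2$. For such $x$, at least $\frac12e^{(\delta-\e')n}$ cylinders contain a point of $\Sigma'$ whose flag lies in $W(x)$. Hence
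\[\mu\{x'\in\Sigma':\dist(\xi^+(x'),W(x))\le e^{-(r+2)t}\}\ge\tfrac14e^{-2\e'n}.\]
Draw $r$ independent points from $\mu$. By Lemma \ref{l:nc}, with probability at least $8^{-r}e^{-2r\e'n}$ they all lie in this set and each flag is at distance at least $e^{-t}$ from the span of the previous ones. Their span is then within $O(e^{-2t})$ of $W(x)$. For $e^{-t}$-separated values of $W(x)$ these events are disjoint, so there are at most $8^re^{2r\e'n}$ such values.
\end{proof}

\begin{lemma}\label{l:idem}
Let $\mathcal K\subset\mathrm{End}(V)$ be a compact set of idempotents different from $0$ and $1$. Then $\sum_{\gamma:\,\gamma^{-1}e\gamma\in\mathcal K}e^{-\delta|\gamma|}$ is bounded uniformly in $e\in\mathcal K$.
\end{lemma}
\begin{proof}
Write $g\cdot e$ for $geg^{-1}$. We first claim that, for an idempotent $e_0\ne0,1$, the weights which occur in the elements of $U^-\cdot e_0$ span $\fa^*$. Otherwise some $w\in\fa\setminus\{0\}$ annihilates this orbit. The Lie algebra of the stabiliser of $e_0$ then contains $\mathrm{Ad}(U^-)w$, and hence the ideal of $\mathrm{Lie}(U^-)$ generated by $\fg_{-\alpha}$, for a simple root with $\alpha(w)\ne0$. This ideal is $\mathrm{Lie}(U_{-p})$, where $p$ is the fundamental coweight of $\alpha$. In a non-trivial irreducible representation, the $U_{-p}$-fixed vectors form the lowest eigenspace of $p$, whose eigenvalue is negative. So $a(tp)\cdot e_0$ converges to a scalar. This is impossible because $e_0$ has two eigenvalues.

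Write $\gamma=kal$. By compactness, it suffices to sum over those $\gamma$ for which $(l,\gamma^{-1}\cdot e)$ is close to a given point $(l_0,e_0)$. As the support of $m$ is Zariski dense, it contains a flag $l_0^{-1}u_0P$, $u_0\in U^-$, such that the weights of $u_0^{-1}l_0\cdot e_0$ span $\fa^*$. Let $O$ be a small neighbourhood of this flag.

Suppose that $\gamma O\cap\gamma'O\ne\emptyset$. In the notation of Lemma \ref{l:shadow}, both $e_1:=u^{-1}l\gamma^{-1}\cdot e$ and $e_2:=u'^{-1}l'\gamma'^{-1}\cdot e$ are close to $u_0^{-1}l_0\cdot e_0$. By that lemma, $a(w)\cdot e_2$ and $a(-w)\cdot e_1$ are bounded. Hence a spanning set of weights is bounded in absolute value on $w$. So $w$ is bounded, and so is $\gamma^{-1}\gamma'$. The sets $\gamma O$ thus have bounded overlap, and $m(\gamma O)\ge e^{-\delta|\gamma|}m(O)$ by \eqref{e:m}.
\end{proof}

\begin{proposition}\label{p:nondeg}
Almost surely, $W=V$ and $W^*=V^*$.
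\end{proposition}
\begin{proof}
\textsc{Step 1: The space $Z:=W\cap(W^*)^\perp$ is zero.} Suppose not. The space $Z$ is equivariant and has constant dimension. On sets of measure close to one it is a Lipschitz function of $(W,W^*)$, so Lemma \ref{l:zero} applies to it.

Let $\mathbf V$ be the tensor power of $\fg$ containing $V$, and $q:=\dim\mathrm{End}(\mathbf V)$. Fix a large even integer $B$. For a large integer $L$, put $L_i:=B^iL$ and $t:=L_{q+2}$. Given a subspace $Z'$, let $\mathfrak A_i\subset\mathrm{End}(\mathbf V)$ be the real algebra generated by all $\gamma\in B_{L_i}$ with $\dist(\gamma Z',Z')\le e^{-t}$. Then $\mathfrak A_i=\mathfrak A_{i+1}$ for some $i\le q$.

Let $\e>0$. By Lemma \ref{l:zero}, stationarity and the pigeonhole principle, for large $L$ there are an index $i$, subspaces $Z'$ and $Z_0\subset W_0$, and a set $\Sigma'\subset\Sigma_N$ of measure at least $e^{-\e t}$ with the following properties, where $n:=L_{i+1}/2$.
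\begin{itemize}
\item The algebras of $Z'$ satisfy $\mathfrak A_i=\mathfrak A_{i+1}=:\mathfrak A$.
\item On $\Sigma'$, the spaces $W(x)$, $Z(x)$, $Z(\theta^nx)$ are within $e^{-2t}$ of $W_0$, $Z_0$, $Z'$.
\item On $\Sigma'$, the norm of $g_n$ on $Z(\theta^nx)$ is at most $e^{-cn}$ times its norm on $\xi^+(\theta^nx)$.
\end{itemize}
The last property follows from \eqref{e:met} and $Z\subset\ker\xi^-$. Here and below, $c$ and $C$ do not depend on $B$ or $\e$. For $x,x'\in\Sigma'$, the second property gives $g_n(x)^{-1}g_n(x')\in\mathfrak A$.

By (A), the algebra $\mathfrak A$ is semisimple. It has a basis $(b_j)$ consisting of products of at most $q$ generators of $\mathfrak A_i$. Let $(b_j^*)$ be the dual basis for the trace form of the regular representation. Its coefficients in the basis $(b_j)$ lie in a fixed number field and have height, hence absolute value, at most $e^{CL_i}$. Let $\pi_0$ be the orthogonal projection of $V$ onto $Z'$, and set $\pi:=\sum_jb_j\pi_0b_j^*$. The identities
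\[\textstyle\sum_jb_jb_j^*=1,\qquad\sum_jbb_j\otimes b_j^*=\sum_jb_j\otimes b_j^*b\quad(b\in\mathfrak A)\]
show that $\pi$ commutes with $\mathfrak A$, and that $(1-\pi_0)\pi$ and $(1-\pi)\pi_0$ have norm at most $e^{CL_i-t}$. Also $\|\pi\|\le e^{CL_i}$.

Thus $\pi':=g_n\pi g_n^{-1}$ is constant on $\Sigma'$. Let $\xi$ be a unit vector in $\xi^+(x)$. If $B$ is large, the third property gives $\|\pi'\xi\|\le e^{-cn/2}$. Moreover, $\|\pi'\|\le e^{Cn}$, and $1-\pi'$ has norm at most $e^{Cn-t}$ on $Z_0$. Hence $\xi$ is within $2e^{-cn/2}$ of the fixed space $(1-\pi')(W_0\ominus Z_0)$, of dimension less than $r$. As $t/n$ is bounded in terms of $B$, this contradicts Lemma \ref{l:nc} for small $\e$.

\step{Step 2: Conclusion} By Step 1 and its time reversal, $V=W\oplus(W^*)^\perp$. Let $e(x)$ be the associated projection onto $W$. By Lemma \ref{l:zero}, the pair $(W,W^*)$, rounded to precision $e^{-Cn}$, has entropy $o(n)$. If $C$ is large, its translates by $g_k^{-1}$, $k\le n$, stay within $o(1)$ of the true pair at $\theta^kx$. Lemma \ref{l:usc} now gives $h^+(W,W^*)=\delta$. So $e$ is $\cP$-measurable.

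If $W\ne V$, choose $\mathcal K$ as in Lemma \ref{l:idem} such that $E:=\{e\in\mathcal K\}$ has positive measure. Then $\gamma^{-1}e(x)\gamma\in\mathcal K$ for all $\gamma\in A_E(x)$, and Lemma \ref{l:idem} contradicts Lemma \ref{l:return}.
\end{proof}

\section{Holonomy and full dimension}

In this section and the next, random variables depend on a parameter $R\to\infty$, and limits are taken along a fixed ultrafilter. We write $\bH:=\lim H/R$. All discrete variables take $e^{O(R)}$ values, so events of probability $o(1)$ do not affect $\bH$. If $Y$ takes values in a compact manifold, $Y^s$ denotes its discretisation at precision $e^{-sR}$.

Variables are called \emph{independent} if the mutual information of their discretisations is $o(R)$ for every $s$. In this case, by Markov's inequality, the joint law of the discretisations is at most $e^{o(R)}$ times the product law outside an event of probability $o(1)$. If $Y'$ is the image of $Y$ under a bundle map with fibres of dimension $d$, we call $Y$ \emph{full over} $Y'$ if $\bH(Y^s\mid Y'^s)=ds$ for all $s$. Then also $\bH(Y^s\mid Y'^{s'})=ds$ for $s'\ge s$, and the conditional laws are dominated in the same sense by volume on the fibres.

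A sequence of measures $\nu$ on an irreducible real variety is \emph{spread} if, for each degree, there is $\sigma>0$ such that
\[\nu\{|f|\le e^{-tR}\}\le e^{-\sigma tR+o(R)}\qquad(t>0),\]
uniformly in the polynomial functions $f$ of at most that degree and of norm one. A random variable is spread if its law is spread after discarding an event of probability $o(1)$. By Lemma \ref{l:nc} and Proposition \ref{p:nondeg}, \emph{the flags $\xi^\pm$ are spread}. We use two permanence properties on compact varieties.
\begin{enumerate}
\item[(S1)] Tuples of independent spread variables are spread. If $Y$ is full over a spread variable, in a homogeneous bundle whose fibres are flag manifolds, then $Y$ is spread.
\item[(S2)] The image of a spread measure under a rational map with Zariski dense image is spread. This is uniform in compact families of such maps with continuously varying numerators and denominators.
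\end{enumerate}
For (S1), apply the hypothesis on the base to the fibre integral of $f^2$. Then apply the hypothesis on the fibre, or Remez's inequality, with $t/2$. For (S2), clear denominators in the pullback of $f$. The numerator is non-zero, so its norm is bounded below by compactness.

The next lemma is the usual flattening consequence of a product theorem (see \cite[Lemma 4.1]{BIS} for simple groups). Write $N(A,\varrho)$ for covering numbers. He and de Saxc\'e \cite[Theorem 2]{HS} prove the following for a perfect real Lie group $L$ and a small neighbourhood of its identity. For $\sigma>0$ and $d<\dim L$ there is $\e_0>0$ such that, for small $\varrho$, a subset $A$ of this neighbourhood satisfies $N(AAA,\varrho)\ge\varrho^{-\e_0}N(A,\varrho)$ provided that
\begin{itemize}
\item $N(A,\varrho)\le\varrho^{-d}$,
\item the projection of $A$ to each simple factor has $r$-covering number at least $\varrho^{\e_0}r^{-\sigma}$ for all $r\ge\varrho$,
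\item $A$ is not contained in the $\varrho^{\e_0}$-neighbourhood of a proper closed connected subgroup.
\end{itemize}

\begin{lemma}\label{l:flat}
Let $L$ be an open subgroup of the real points of a connected adjoint semisimple group. For $\sigma,\e>0$ there is $J$ with the following property. Let $\varrho=e^{-sR}$, and let $\nu_1,\dots,\nu_J$ be measures of mass at most one, supported on matrices of norm $e^{o(R)}$. Suppose that $\nu_i\{|f|\le r\}\le e^{o(R)}r^\sigma$ for all $r\ge\varrho$ and all affine functions $f$ of the matrix entries which have norm one as functions on $L$. Then $\nu_1*\dots*\nu_J$ gives mass at most $\varrho^{\dim L-\e}$ to every ball of radius $\varrho$.
\end{lemma}
\begin{proof}
The hypothesis is stable under convolution and under translation by elements of norm $e^{o(R)}$. It controls the preimages of balls in the simple factors. It also controls neighbourhoods of proper closed connected subgroups, since such a subgroup either preserves a subalgebra which is not an ideal or centralises a simple factor.

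Let $\|\nu\|$ be the $L^2$-norm of $\nu$ smoothed at scale $\varrho$. Suppose that $\nu,\nu'$ satisfy the hypothesis, that $M:=\max(\|\nu\|,\|\nu'\|)\ge\varrho^{-\e/4}$, and that $\|\nu*\nu'\|\ge\varrho^{\e'}M$. After cutting both measures into $e^{o(R)}$ pieces and translating, we may assume that they live near the identity. Dyadic decomposition gives level sets of the two smoothed measures which have volume $\varrho^{O(\e')}M^{-2}$, mass at least $\varrho^{O(\e')}$, and maximal multiplicative energy up to $\varrho^{O(\e')}$. The Balog--Szemer\'edi--Gowers theorem \cite[Theorem 6.10]{Ta} then gives a set $A$ with
\[N(AAA,\varrho)\le\varrho^{-O(\e')}N(A,\varrho),\qquad N(A,\varrho)\le\varrho^{-\dim L-O(\e')}M^{-2},\]
such that a translate of its $O(\varrho)$-neighbourhood has $\nu$-mass at least $\varrho^{O(\e')}$. For small $\e'=\e'(\sigma,\e)$, this contradicts the product theorem.

Hence a bounded number of doublings brings the norm below $\varrho^{-\e/3}$. One further convolution and the Cauchy--Schwarz inequality finish the proof.
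\end{proof}

\begin{proposition}\label{p:hol}
Let $p,y\in\fa$ with $p\ne0$, and let $\zeta\in G$ be random with $\ell(\zeta)=o(R)$. Put $\eta^\pm:=\zeta P_{\pm p}$ and $F^\pm:=\zeta P_{y\pm Tp}$, where $T$ is large. Suppose that $\eta^\pm$ are spread, that $F^+$ is independent of $\eta^-$, and that $F^-$ is independent of $\eta^+$. Then $F^+$ is full over $\eta^+$.
\end{proposition}
\begin{proof}
Using piecewise smooth sections, write $\eta^+=kP_p$ and $\eta^-=k'P_{-p}$ with $k,k'\in K$. Then $F^+$ and $F^-$ correspond to points $z,z'$ of $Z:=M_p/(M_p\cap P_y)$. They satisfy $z'=\lev(k'^{-1}k)z$, where $\lev$ is the middle component in $U_{-p}M_pU_p$. The group $M_p$ acts on $Z$ through its adjoint semisimple quotient $L$.

\step{Step 1: The holonomy map} For a chain of successively opposite flags, put
\[\hol(k_0,k_1',k_1,\dots,k_b',k_b):=\lev(k_b'^{-1}k_b)^{-1}\lev(k_b'^{-1}k_{b-1})\cdots\lev(k_1'^{-1}k_1)^{-1}\lev(k_1'^{-1}k_0)\in L.\]
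This makes sense for representatives in $G$, is invariant under left translation, and depends only on the flags of the inner entries. It is a rational function whose denominator is a power of the polynomial expressing that successive flags are opposite.

For $k_0=k_b=1$ and varying $b$, the values form a normal subgroup of $L$. This subgroup contains $\lev(e^{-X}e^Y)$ for small $X\in\mathrm{Lie}(U_p)$ and $Y\in\mathrm{Lie}(U_{-p})$. The mixed derivative of this expression at zero is the $\mathrm{Lie}(M_p)$-component of $-[X,Y]$. These components span $\mathrm{Lie}(M_p)$, because together with $\mathrm{Lie}(U_{\pm p})$ they span an ideal of the simple algebra $\fg$. The normal subgroup therefore centralises no simple factor, so it is open. By Baire's theorem, the semialgebraic set of values has an interior point for some $b$.

Any two flags have a common opposite. After increasing $b$, the map $\hol(k_0,\,\cdot\,,k_b)$ thus has Zariski dense image for all $k_0,k_b\in K$. By (S1) and (S2), it maps products of spread measures to spread measures, uniformly in $k_0$ and $k_b$.

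\step{Step 2: Resampling} Fix $s,\e>0$ and discretise at precision $e^{-sR}$. Form the Markov chain
\[(k_0,z_0),\ (k_1',z_1'),\ (k_1,z_1),\ \dots,\ (k_{Jb},z_{Jb}),\]
in which each adjacent pair has the joint law of $(k,z)$ and $(k',z')$. By hypothesis, each new $k_i'$ or $k_i$ is independent of all that precedes it. Outside an event of probability $o(1)$, the law of $((k_0,z_0),k_1',k_1,\dots,k_{Jb})$ is therefore at most $e^{o(R)}$ times the product of the spread parts of the marginals. We may also assume that all Levi components have norm $e^{o(R)}$. Then $z_{Jb}$ is, up to $e^{-sR+o(R)}$, the image of $z_0$ under a product of $J$ holonomies.

Under the product law these holonomies are exactly independent given $z_0,k_0,k_b,\dots,k_{Jb}$. Lemma \ref{l:flat} applies to them for a suitable $J$. As the orbit maps $L\to Z$ are submersions, each cell of $Z$ receives conditional mass at most $e^{-(\dim Z-\e)sR+o(R)}$. So any family of $e^{(\dim Z-2\e)sR}$ cells, depending on $k_{Jb}$, contains $z_{Jb}$ with probability $o(1)$ under the true law. Hence $\bH(z^s\mid k^s)\ge(\dim Z-2\e)s$.
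\end{proof}

\section{Rigidity of parallel orbits}

Let $\chi$ be the sum, with multiplicities, of the roots which are positive on $v$. Then $\chi(v)=2\rho(v)>0$. Write $M:=M_v$.

\begin{defn}\label{d:comp}
Let $\e>0$, $R\in\mathbb N$ and $n:=\lfloor R/\e\rfloor$. A point $x$ satisfying \eqref{e:met} is $(\e,R)$-\emph{regular} if
\begin{enumerate}
\item[(i)] $\ell(g_{-k}^{-1}\zeta(x)a(-kv))\le\e R$ for $0\le k\le n$,
\item[(ii)] the empirical measure of $(\theta^{-k}x,\zeta(\theta^{-k}x))$, $0\le k\le n$, is $\e$-close to the law of $(x,\zeta(x))$,
\item[(iii)] $\mu[x_{1-n}\dots x_0]\le e^{-(\delta-\e)n}$.
\end{enumerate}
A regular point $x'$ is an $(\e,R)$-\emph{companion} of the regular point $x$ if, for some $\gamma\in\Gamma$,
\[\zeta(x)^{-1}\gamma\,\zeta(x')=u\,k_1a(Rw)k_2\,b\,u'.\]
Here $u,u'\in U_{-v}$ with $\ell(u),\ell(u')\le\e R$, and $k_1,k_2\in K\cap M$. Furthermore, $w\in\fa$ satisfies $1\le\|w\|\le2$ and $|\chi(w)|\le\e$, and $\|b-1\|\le e^{-R/\e^2}$.
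\end{defn}

In other words, the two backward orbits run along the edges of a flat strip of width comparable with $R$. For fixed $\e$, almost every point is regular for all large $R$.

\begin{theorem}\label{t:rigid}
There is $\e>0$ such that, for all large $R$, the set of points with an $(\e,R)$-companion has measure at most $e^{-\e n}$.
\end{theorem}

\begin{proof}
Suppose not. We deduce that $\delta\ge2\rho(v)$, contrary to the standing assumption.

\step{Step 1: Cutting the strip} There are $\e_j\to0$ and $R_j\to\infty$ for which the bound fails; we drop the index. The points with a companion meet at least $e^{(\delta-2\e)n}$ cylinders $[x_{1-n}\dots x_0]$. Choose one such point $x$ in each cylinder, together with a companion $x'$. By the pigeonhole principle, we may keep $e^{(\delta-o(1))n}$ pairs whose vectors $w$ converge uniformly to a limit, again called $w$. As $w\ne0$ and $\chi(w)=0$, the vectors $v$ and $w$ span a plane $\Pi$.

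Choose a pair uniformly, and $k$ uniformly in $[0,n]$. By (ii), the laws of
\[\big(\theta^{-k}x,\ g_{-k}(x)^{-1}\zeta(x)k_1(M\cap P_w)\big)\quad\text{and}\quad\big(\theta^{-k}x',\ g_{-k}(x')^{-1}\zeta(x')k_2^{-1}(M\cap P_{-w})\big)\]
converge along a subsequence to invariant extensions $(x,c)$ and $(x',c')$ of $\mu$, with $c\subset\zeta(x)M$ and $c'\subset\zeta(x')M$. For $p=w+tv$, these define flags $\eta_p:=cP_p$ and $\eta_{-p}:=c'P_{-p}$. We claim that
\begin{equation}\label{e:cut}
h^+(\eta_p)+h^+(\eta_{-p})\ge\delta,\qquad h^-(\eta_p)+h^-(\eta_{-p})\ge\delta\qquad(t\in\mathbb R).
\end{equation}
Let $k\in[\sqrt\e n,(1-\sqrt\e)n]$ and $k'=k-tR+O(1)$. Put $\beta:=g_{-k}(x)^{-1}\zeta(x)a(-kv)$, and define $\beta'$ likewise from $x'$ and $k'$. The element joining the two orbits is
\[\gamma_{k,k'}:=g_{-k}(x)^{-1}\gamma g_{-k'}(x')=\beta\,b_1\,k_1a(Rp+o(R))k_2\,b_2\,\beta'^{-1},\]
where $b_1=a(kv)ua(-kv)$ and $b_2=a(k'v)bu'a(-k'v)$ are within $e^{-R}$ of the identity. By (i), it determines the flags $\beta k_1P_p$ and $\beta'k_2^{-1}P_{-p}$ up to $o(1)$. These converge in law, jointly with the letters, to $\eta_p$ and $\eta_{-p}$.

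Reveal $\gamma_{k,k'}$ for the largest $k$. By discreteness, this costs entropy $O(R)=o(n)$. Then reveal the letters of $x$ and $x'$ alternately, going forward in time. The current $\gamma_{k,k'}$ is known at every moment, and the total entropy is $(\delta-o(1))n$. The entropy of each letter is at most its entropy given the approximate flag and the preceding $L$ letters of the same sequence. Lemma \ref{l:usc}(i), followed by $L\to\infty$, gives the first inequality in \eqref{e:cut}. Going backward in time gives the second.

\step{Step 2: A random flat} From now on we only use the two extensions, and $R\to\infty$ is a new parameter as in Section 4. For large $T$, the flags $\eta_{\pm w+Tv}$ refine $\xi^+$, so their $h^+$ vanishes. By \eqref{e:cut}, $h^+(\eta_{\pm w-Tv})=\delta$. Since $H(g_n)=\delta n+o(n)$, each of $\eta_{\pm w-Tv}$ is independent of $\xi^+$. In the same way, each of $\eta_{\pm w+Tv}$ is independent of $\xi^-$. By Proposition \ref{p:hol}, $c$ and $c'$ are full over $(\xi^+,\xi^-)$. By (S1) and (S2), all flags $\eta_{\pm p}$ are spread.

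The letters in a window of length $O(R)$ are determined, up to entropy $o(R)$, by $\xi^\pm$ at precision $e^{-O(R)}$. If $L/R\to\infty$ slowly enough, $c$ and $c'$ therefore remain full given the letters in $[-L,L]$. Choose an interval $I$ of length $L$ with centre uniform in $[-L/4,L/4]$. Couple $(x,c)$ and $(x',c')$ so that $x=x'$ on $I$, and so that they are conditionally independent given $I$ and this word.

The flags $\xi^\pm$ of $x$ and $x'$ then agree up to an error exponentially small in $L$, which is negligible at all our scales. The pair $(c,c')$ is jointly full over $(\xi^+,\xi^-)$. By Remez's inequality, $c$ and $c'$ are opposite flags of $M$ with transversality at least $e^{-o(R)}$, outside an event of probability $o(1)$. So they have a common representative $\zeta\in G$ with $\ell(\zeta)=o(R)$. Shifting by $O(R)$ steps changes the coupling by $o(1)$ in total variation.

\step{Step 3: The entropy of a polygon} Write the points of $\Pi$ as $sv+\tau w$, and put $f_t:=s+t\tau$. Choose a finite set $\mathcal T\subset\mathbb R$ such that every difference of two weights of $\fg$ restricts on $\Pi$ to a multiple of $\tau$ or of some $f_t$, $t\in\mathcal T$. All subsets $\Delta\subset\Pi$ below are finite and tacitly include $0$. The \emph{hull} of $\Delta$ is the polygon on which each of the functionals $\pm f_t,\pm\tau$ is at most its maximum on $\Delta$.

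Let $\langle\Delta\rangle$ be the tuple of points $\zeta a(Rp)K$, $p\in\Delta$, discretised at unit scale. Set
\[\Phi(\Delta):=\bH(\langle\Delta\rangle),\qquad\Phi(\Delta\mid B):=\Phi(\Delta\cup B)-\Phi(B).\]
The conditional entropy $\Phi(\Delta\mid B)$ decreases as $B$ grows. Furthermore:
\begin{enumerate}
\item[(a)] $\Phi(\Delta)$ depends only on the hull and is Lipschitz in the points of $\Delta$.
\item[(b)] $\Phi(\Delta-sv)=\Phi(\Delta)$ if $sv\in\Delta$, and $\Phi(\{-sv,s'v\})=\delta(s+s')$ for $s,s'\ge0$.
\end{enumerate}
For (a), suppose that $a(-Rp)ga(Rp)$ has norm $e^{o(R)}$ for all $p\in\Delta$. Inspection of each matrix entry shows that the same holds on the hull. The Lipschitz bound follows from the exponential volume growth of $G/K$. For (b), note that $\langle sv\rangle$ and $g_{\lfloor sR\rfloor}$ determine each other up to entropy $o(R)$, by \eqref{e:met} and discreteness. Now use the shift invariance from Step 2.

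Define
\[\Phi^0(\Delta):=\inf_T\Phi(\Delta\mid\{\pm Tv\}),\qquad\Phi^\pm(\Delta):=\inf\{\Phi(\Delta\mid B):\pm f_t\le0\text{ on $B$ for all }t\in\mathcal T\}.\]
By (a), $\Phi^0$ depends only on the maxima of $\pm\tau$, and $\Phi^\pm$ only on the maxima of the $\pm f_t$. Put $B^\pm_T(\Delta):=\{\pm2Tv\}\cup\{\pm Tv+\tau w:sv+\tau w\in\Delta\}$. By (b), for $s\ge0$ and $T\to\infty$,
\begin{equation}\label{e:long}
\Phi(B_T^-(\Delta)\cup\{sv\})=(2T+s)\delta+\Phi^0(\Delta)+o(1).
\end{equation}
Every $B$ in the definition of $\Phi^+$ lies in the hull of $B_T^-(B)$ for large $T$. Hence $\Phi^+(\{sv\})=\delta s$, that is, $\langle sv\rangle$ is independent of all these $\langle B\rangle$. As $\Delta$ lies in the hull of $B_T^-(\Delta)\cup\{sv\}$ for large $s$ and $T$, it follows that
\begin{equation}\label{e:att}
\Phi^+(\Delta)=\Phi(\Delta\mid B_T^-(\Delta))\qquad(T\text{ large}).
\end{equation}

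\step{Step 4: The functions $\Phi^\pm$ are linear} Regard $\Phi^+$ as a function of the vector $r=(\max_\Delta f_t)_{t\in\mathcal T}$, which ranges over the non-negative convex functions on $\mathcal T$. By (b) and Step 3, $\Phi^+(r+s)=\Phi^+(r)+\delta s$. This formula extends $\Phi^+$ to a Lipschitz function on all convex $r$. Let $\mathbf t$ be the vector $(t)_{t\in\mathcal T}$. We first show that
\begin{equation}\label{e:two}
\Phi^+(\tau\mathbf t)+\Phi^+(-\tau\mathbf t)\le0\qquad(\tau>0).
\end{equation}
For $p$ in the half-plane $\tau>0$, define $\Psi(p)\ge\Phi^+(\{p\})$ by restricting the infimum to sets $B\subset\{\tau\ge0\}$. The kernels of the roots cut $\Pi$ into sectors. Let $p'=w+tv$ lie in an open sector whose closure contains $p$. Then $\eta_{p'}$ determines $\langle p\rangle$. Together with $\xi^-$, it determines $\eta_{w-Tv}$ and hence $\langle B\rangle$. Therefore $\Phi(\{sv\}\mid B\cup\{p\})\ge sh^+(\eta_{p'})$. Expanding $\Phi(\{p,sv\}\mid B)$ in both orders gives
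\[\Psi(p)+sh^+(\eta_{p'})\le\delta s+\Psi(p-sv).\]
For large $T$ we have $\Psi(\tau(w-Tv))=0$. Crossing the sectors one at a time, we obtain
\[\Phi^+(\tau(T+\mathbf t))\le\tau\int_{-T}^T\big(\delta-h^+(\eta_{w+tv})\big)\,dt.\]
The same holds with $-\mathbf t$ and $\eta_{-w-tv}$. By \eqref{e:cut}, the two right hand sides add up to at most $2\tau T\delta$. This is \eqref{e:two}.

On the open cone of strictly convex $r$, the coordinates can be varied separately. Increasing one coordinate can only decrease the increment of $\Phi^+$ in another, since conditioning reduces entropy. The Hessian $(H_{tt'})$ of a mollification of $\Phi^+$ thus has non-positive entries off the diagonal. Its rows add up to zero, so the second derivative in the direction $\mathbf t$ is
\[-\tfrac12\sum_{t,t'}H_{tt'}(t-t')^2\ge0.\]
Hence the mollification is convex on each line $r+\mathbb R\mathbf t$. By \eqref{e:two} and the Lipschitz property, its even part on that line is bounded above. It is therefore affine on the line, and all $H_{tt'}$ vanish. As $\Phi^+(0)=0$, the function $\Phi^+$ is linear. By time reversal, so is $\Phi^-$.

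\step{Step 5: Opposite flags are independent} We claim that $\Phi=\Phi^++\Phi^-+\Phi^0$. With $B^\pm:=B^\pm_T(\Delta)$, submodularity of entropy gives
\[\Phi(\Delta)+\Phi(B^-\cup B^+)\le\Phi(\Delta\cup B^-)+\Phi(\Delta\cup B^+).\]
Here $\Phi(B^-\cup B^+)\ge4T\delta+\Phi^0(\Delta)$. So \eqref{e:long}, \eqref{e:att} and their time reversals give the upper bound for $\Phi$.

For the lower bound, use the maxima of $\pm f_t$ and $\pm\tau$ as coordinates on the cone of hulls. In the interior of this cone, enlarge $\Delta$ to $\Delta'$ by increasing one coordinate slightly. At most one of $\Phi^+,\Phi^-,\Phi^0$ changes, and its increment is a limit of terms $\Phi(\Delta'\mid\Delta\cup B)\le\Phi(\Delta'\mid\Delta)$. The Lipschitz function $\Phi-\Phi^+-\Phi^--\Phi^0$ is therefore non-decreasing in each coordinate, hence along rays. It vanishes at the origin, which proves the claim.

Let $p\in\Pi$. By Step 4, $\Phi^\pm(\{p,-p\})=\Phi^\pm(\{p\})+\Phi^\pm(\{-p\})$. The same holds for $\Phi^0$, because $(c,c')$ is jointly full over $(\xi^+,\xi^-)$. So $\langle p\rangle$ and $\langle-p\rangle$ are independent. Replacing $p$ by large multiples shows that $\zeta P_p$ and $\zeta P_{-p}$ are independent.

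\step{Step 6: Going around the flat} Number the sectors cyclically from $0$ to $2k-1$, with $v$ in the closure of sector $0$. Let $F_j$ be the flag of sector $j$, and $E_j$ the flag of the ray between sectors $j$ and $j+1$. The flags $E_j$ and $E_{j+k}$ are spread by Step 2. By Step 5, $F_j$ is independent of $E_{j+k}$, and $F_{j+k+1}$ is independent of $E_j$. Proposition \ref{p:hol} shows that $F_j$ is full over $E_j$.

The pair $(F_0,F_k)$ determines all $F_j$, and $(E_j,F_{j+k})$ determines $F_{j+1},\dots,F_{j+k}$, through maps with Lipschitz constant $e^{o(R)}$. Hence
\[\bH(F_0^s)\ge\sum_{j<k}\bH(F_j^s\mid F_{j+1}^s,\dots,F_k^s)\ge\sum_{j<k}\bH(F_j^s\mid E_j^s,F_{j+k}^s)=\sum_{j<k}\bH(F_j^s\mid E_j^s).\]
Each root which is positive on sector $0$ vanishes on exactly one of these $k$ rays. The last sum is therefore $s$ times the dimension of the flag manifold of $F_0$. It follows that $\bH((\xi^+)^s)=s\dim\cF_v$ for all $s$.

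The flags compatible with a given value of $\langle v\rangle$ lie in a shadow of volume $e^{-2\rho(v)R+o(R)}$. For large $s$, this gives $\bH((\xi^+)^s)\le\Phi(\{v\})+s\dim\cF_v-2\rho(v)$. Thus $\delta=\Phi(\{v\})\ge2\rho(v)$.
\end{proof}

\section{Growth and amenability of Schreier graphs}

Fix $\e$ as in Theorem \ref{t:rigid}. By the Borel--Cantelli lemma and Egorov's theorem, there are $R_0$ and a set $\Sigma_0$ of positive measure on which \eqref{e:met} is uniform, and whose points are $(\e,R)$-regular without companion for all $R\ge R_0$.

Let $\zeta_0$ lie in the essential range of $\zeta$ on $\Sigma_0$. By Zariski density, every $\Gamma$-orbit in $\cF_v$ meets the open cell $\zeta_0U_{-v}P_v$. So the cell has a relatively compact open subset $O$, finitely many translates of which cover $\cF_v$. In particular, $m(O)>0$. After shrinking $\Sigma_0$, there is a compact set $\mathcal U\subset U_{-v}$ with $O\subset\zeta(x)\mathcal UP_v$ for all $x\in\Sigma_0$, and $\zeta$ is bounded on $\Sigma_0$. Put
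\[A:=\{g_{-n}(x)^{-1}:x\in\Sigma_0,\ n\ge1\},\qquad b_\xi(y):=-\log\|y^{-1}\hat\xi\|,\]
where $\hat\xi$ is a unit vector in the translate of $\bigwedge^{\mathrm{top}}\mathrm{Lie}(U_v)$ which corresponds to $\xi\in\cF_v$. By \eqref{e:met}, for $\gamma\in A$ with $|\gamma|\to\infty$, the diameter of $\gamma O$ tends to zero, and $b_\xi(\gamma)=(\chi(v)+o(1))|\gamma|$ on $\gamma O$.

\begin{lemma}\label{l:overlap}
There is $C$ such that, for every finite set $F\subset\Gamma$ and all large $N$,
\[\#\{y\in F(A\cap B_N):\xi\in yO\}\le CN\qquad(\xi\in\cF_v).\]
\end{lemma}
\begin{proof}
Let $y=g\,g_{-n}(x)^{-1}$ and $y'=g'g_{-n'}(x')^{-1}$, with $g,g'\in F$ and $x,x'\in\Sigma_0$. Suppose that $\xi\in yO\cap y'O$ and $|b_\xi(y)-b_\xi(y')|\le1$. It suffices to bound $\ell(y^{-1}y')$, independently of $F$, once $n$ is large in terms of $F$.

We have $n'=n+o(n)$. Choose $u,u'\in\mathcal U$ with $\xi=y\zeta(x)uP_v=y'\zeta(x')u'P_v$. By \eqref{e:met}, $y\zeta(x)u=\beta a(nv)$ and $y'\zeta(x')u'=\beta'a(nv)$, where $\ell(\beta),\ell(\beta')=o(n)$ and $\beta^{-1}\beta'\in P_v$. Consequently,
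\[\zeta(x)^{-1}y^{-1}y'\zeta(x')=u\,q\,b\,u'^{-1},\qquad q\in M,\quad\ell(q)=o(n),\quad\|b-1\|\le e^{-cn}.\]
Write $q=k_1a(p)k_2$ with $k_i\in K\cap M$. Then $\chi(p)=b_\xi(y')-b_\xi(y)+O(1)$ is bounded independently of $F$. If $\|p\|$ exceeded a constant independent of $F$, then $x'$ would be an $(\e,\lfloor\|p\|\rfloor)$-companion of $x$. Hence $p$ is bounded.
\end{proof}

\begin{theorem}\label{t:hard}
Let $Y$ be a $\Gamma$-set without invariant mean. Then there are $c,C>0$ such that $\#\{\gamma\in B_n:\gamma y'=y\}\le Ce^{(\delta-c)n}$ for all $y,y'\in Y$ and all $n$.
\end{theorem}
\begin{proof}
By the Hahn--Banach theorem, there are finitely many $\varphi_i\in\ell^\infty(Y)$ and $\gamma_i\in\Gamma$ with $\sum_i(\varphi_i-\varphi_i\circ\gamma_i)\ge1$. Let $\Omega$ be the spectrum of the closed invariant algebra which they generate. It is metrisable and has no invariant probability measure. If the assertion fails, Proposition \ref{p:mu} provides $\mu$ and $\lambda$. We show that some value of $\lambda$ has a finite orbit. The average over this orbit is invariant, which is a contradiction.

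\step{Step 1: The law of $\lambda$ has an atom} By \eqref{e:m} and Lemma \ref{l:overlap}, $\sum_{\gamma\in A\cap B_N}e^{-\delta|\gamma|}\le CN$. Hence $\sum_{\gamma\in A}e^{-s|\gamma|}\le C/(s-\delta)$ for $s$ slightly larger than $\delta$. Let $E:=\{\mu(\Sigma_0\mid\cP)>0\}$, so that $g_{\tau_k}\in A$ almost surely. Take $x$ with law $\mu_E$ and, independently, $k$ uniform in $(N,2N]$. Put $\gamma:=g_{\tau_k}(x)$. By Lemma \ref{l:return}, and by Gibbs's inequality with $s=\delta+1/N$,
\[H(\gamma\mid\cP)=\log N+\delta\,\mathbb E|\gamma|,\qquad H(\gamma)\le\log N+\delta\,\mathbb E|\gamma|+C.\]
As $\gamma$ determines $x_1,\dots,x_N$, the mutual information of $\cP$ and $\cQ$ under $\mu_E$ is finite. Since $\lambda$ is measurable with respect to both, it has finite entropy, and hence an atom $\lambda_*$.

Let $\Lambda$ be the stabiliser of $\lambda_*$. For a function $\psi$ on $\Gamma$, write
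\[[\psi]_N:=\frac1N\sum_{\gamma\in A\cap\Lambda\cap B_N}e^{-\delta|\gamma|}\psi(\gamma).\]
Then $[1]_N$ is bounded. Lemma \ref{l:return}, applied to $E\cap\{\lambda=\lambda_*\}$, shows that $[1]_N\ge c>0$ along a subsequence.

\step{Step 2: The index of $\Lambda$ is finite} The functions $f_N:=\frac1N\sum_{\gamma\in A\cap\Lambda\cap B_N}\mathbf 1_{\gamma O}$ are uniformly bounded. By \eqref{e:m}, the measure $[\gamma_*(m|_O)]_N$ has a density $\psi_N\le f_N$. Pass to weak$^*$ limits $\psi\le f$ in $L^\infty(m)$, so that $\int\psi\,dm>0$. If $a_\gamma$ is the mean of $f\circ\gamma$ over $O$, then
\begin{equation}\label{e:pos}
m(O)[a_\gamma]_N=\int f\psi_N\,dm\longrightarrow\int f\psi\,dm\ge\int\psi^2\,dm>0.
\end{equation}
For continuous $\varphi$ we have $[\int_O|f-\varphi|\circ\gamma\,dm]_N\le C\|f-\varphi\|_{L^1(m)}$. As the sets $\gamma O$ shrink, this gives
\begin{equation}\label{e:const}
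\Big[\int_O|f\circ\gamma-a_\gamma|\,dm\Big]_N\longrightarrow0.
\end{equation}
If $\gamma_1,\dots,\gamma_J$ lie in distinct cosets $\Lambda\gamma_i$, the sets $\gamma_i^{-1}\Lambda$ are disjoint. By Lemma \ref{l:overlap}, it follows that $\sum_if\circ\gamma_i\le C$ almost everywhere, with $C$ independent of $J$ and of the $\gamma_i$.

Suppose that $\Lambda$ has infinite index. For each $\xi$, finitely many left translates of $\{g\in\Gamma:g\xi\in O\}$ cover $\Gamma$. A group is not a finite union of cosets of subgroups of infinite index (\cite{Ne}), so this set meets infinitely many cosets $\Lambda g$. For each $J$, there are therefore $\gamma_1,\dots,\gamma_J$ in distinct cosets and a set $O'$ of positive measure with $\gamma_iO'\subset O$ for all $i$. For $\gamma\in\Lambda$, integrate $\sum_if\circ\gamma\gamma_i\le C$ over $O'$. By \eqref{e:m} and \eqref{e:const}, we get $J[a_\gamma]_N\le C[1]_N+o(1)$. For large $J$, this contradicts \eqref{e:pos}.
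\end{proof}

\begin{theorem}\label{t:easy}
If $Y=\Gamma/H$ has an invariant mean $\mathfrak M$, then $\delta(H)=\delta$.
\end{theorem}
\begin{proof}
Let $s>\delta(H)$ and $0<\e<1/4$. For $y\in Y$, put $m_y:=\sum_{\gamma H=y}e^{-s|\gamma|}\mathrm{Dirac}_{\gamma P}$. These measures are finite and satisfy $m_y\ge e^{-s|g|}g_*m_{g^{-1}y}$. Hence $D_g(y):=\log(\|m_{g^{-1}y}\|/\|m_y\|)$ is bounded in absolute value by $s|g|$, and $\psi(g):=\mathfrak M(D_g)$ is a homomorphism.

The condition $g\xi\notin l^{-1}U^-P$ is the vanishing at $g$ of a non-zero matrix coefficient of a fixed representation. By Zariski density, there is a finite set $F\subset\Gamma$ on which each such coefficient has at most $\e\#F$ zeros. By compactness, there is a compact set $\mathcal U\subset U^-$ such that, for all $l\in K$ and $\xi\in\cF$, we have $g\xi\in l^{-1}\mathcal UP$ for all but $\e\#F$ elements $g\in F$.

For $\gamma=kal$, put $O_\gamma:=l^{-1}\mathcal UP$. By averaging, there is $g_\gamma\in F$ such that the set $Y_\gamma:=\{y:m_y(g_\gamma^{-1}O_\gamma)\ge\|m_y\|/2\}$ has mean at least $1-2\e$. By Lemma \ref{l:shadow}, the sets $\gamma O_\gamma$ with $|\gamma|=n$ overlap at most $Cn^{\dim\fa}$ times. Adding up their $m_y$-measures gives
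\[\sum_{|\gamma|=n}e^{D_{\gamma g_\gamma}(y)}\,\mathbf 1_{\gamma g_\gamma Y_\gamma}(y)\le Cn^{\dim\fa}e^{sn}.\]
Apply $\mathfrak M$, and use Jensen's inequality on each set $\gamma g_\gamma Y_\gamma$. This yields $\sum_{|\gamma|=n}e^{\psi(\gamma)}\le Cn^{\dim\fa}e^{(1+4\e)sn}$. As $\psi(\gamma^{-1})=-\psi(\gamma)$, the left hand side is at least the number of its terms. Hence $\delta\le(1+4\e)s$.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Theorem A follows from Theorems \ref{t:hard} and \ref{t:easy} with $Y=\Gamma/H$. For Theorem B, let $Y$ be the disjoint union of the $\Gamma/H$ over all subgroups of infinite index. It has no finite orbit, so it has no invariant mean by property (T). Now apply Theorem \ref{t:hard} and the bound $\#B_n\ge e^{\delta n}$.
\end{proof}

\begin{remark}\label{r:end}
Property (A) enters only in Step 1 of the proof of Proposition \ref{p:nondeg}. All other arguments apply to every finitely generated, discrete, Zariski dense subgroup of $G$. For a non-uniform lattice such as $SL_d(\mathbb Z)$, complete reducibility fails in the rational parabolic subgroups, and we do not obtain Theorems A and B in this case.
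\end{remark}

\begin{thebibliography}{99}\small
\bibitem{BG} J.~Bourgain and A.~Gamburd. On the spectral gap for finitely-generated subgroups of $SU(2)$. \emph{Invent. Math.} 171, 2008.
\bibitem{BIS} R.~Boutonnet, A.~Ioana and A.~Salehi Golsefidy. Local spectral gap in simple Lie groups and applications. \emph{Invent. Math.} 208, 2017.
\bibitem{Br} R.~Brooks. The bottom of the spectrum of a Riemannian covering. \emph{J. Reine Angew. Math.} 357, 1985.
\bibitem{Co} J.~M. Cohen. Cogrowth and amenability of discrete groups. \emph{J. Funct. Anal.} 48, 1982.
\bibitem{Cor} K.~Corlette. Hausdorff dimensions of limit sets I. \emph{Invent. Math.} 102, 1990.
\bibitem{CDS} R.~Coulon, F.~Dal'Bo and A.~Sambusetti. Growth gap in hyperbolic groups and amenability. \emph{Geom. Funct. Anal.} 28, 2018.
\bibitem{CDST} R.~Coulon, R.~Dougall, B.~Schapira and S.~Tapie. Twisted Patterson--Sullivan measures and applications to amenability and coverings. \emph{Mem. Amer. Math. Soc.} 1539, 2025.
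\bibitem{DOT} S.~Dey, H.~Oh and K.~Tsouvalas. Directional growth of coamenable normal subgroups: counterexamples and rigidity. arXiv:2606.01459.
\bibitem{DY} L.~Ding and W.~Yang. Growth gaps and exponential genericity in acylindrically hyperbolic groups. arXiv:2607.25578.
\bibitem{EK} M.~Einsiedler and A.~Katok. Invariant measures on $G/\Gamma$ for split simple Lie groups. \emph{Comm. Pure Appl. Math.} 56, 2003.
\bibitem{Gr} R.~I. Grigorchuk. Symmetrical random walks on discrete groups. In \emph{Multicomponent random systems}, Dekker, 1980.
\bibitem{HS} W.~He and N.~de Saxc\'e. Sum-product for real Lie groups. \emph{J. Eur. Math. Soc.} 23, 2021.
\bibitem{JRS} J.~Jaerisch, E.~Rocha and M.~Stadlbauer. Amenable graphs and the spectral radius of extensions of Markov maps. Preprint, arXiv, 2024.
\bibitem{Ja} W.~Jaworski. Strongly approximately transitive group actions, the Choquet--Deny theorem, and polynomial growth. \emph{Pacific J. Math.} 165, 1994.
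\bibitem{Ka} V.~A. Kaimanovich. Lyapunov exponents, symmetric spaces, and a multiplicative ergodic theorem for semisimple Lie groups. \emph{J. Soviet Math.} 47, 1989.
\bibitem{Ke} H.~Kesten. Full Banach mean values on countable groups. \emph{Math. Scand.} 7, 1959.
\bibitem{LY} F.~Ledrappier and L.-S. Young. The metric entropy of diffeomorphisms II. \emph{Ann. of Math.} 122, 1985.
\bibitem{Le} E.~Leuzinger. Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces. \emph{Comment. Math. Helv.} 78, 2003.
\bibitem{Ma} G.~A. Margulis. \emph{Discrete subgroups of semisimple Lie groups}. Springer, 1991.
\bibitem{Mu} K.~Murota. \emph{Discrete convex analysis}. SIAM, 2003.
\bibitem{Ne} B.~H. Neumann. Groups covered by permutable subsets. \emph{J. London Math. Soc.} 29, 1954.
\bibitem{Oh} H.~Oh. Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants. \emph{Duke Math. J.} 113, 2002.
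\bibitem{Qu} J.-F. Quint. Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini. \emph{Travaux math\'ematiques} 14, 2003.
\bibitem{Ro} T.~Roblin. Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative. \emph{Israel J. Math.} 147, 2005.
\bibitem{SY} A.~Skenderi and G.~Yehuda. Growth gaps and generating sets. arXiv:2608.19101.
\bibitem{St} M.~Stadlbauer. An extension of Kesten's criterion for amenability to topological Markov chains. \emph{Adv. Math.} 235, 2013.
\bibitem{Ta} T.~Tao. Product set estimates for non-commutative groups. \emph{Combinatorica} 28, 2008.
\end{thebibliography}
\end{document}
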